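\documentclass[11pt]{amsart}
\usepackage{a4wide, amsmath, amssymb, amsthm}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On spectral gaps for maps to CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best lower bound for the nonlinear spectral gap of a weighted graph that depends only on the usual spectral gap and holds for all complete CAT(0) targets. As applications we extend the spectral gap theorem for bases of a matroid and Minkowski's quadratic inequality for polytopes to all such targets, with sharp constants.
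\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a \emph{weighted graph}, i.e., a finite set $I$ with at least two elements and a symmetric matrix $(m_{ij})_{i,j\in I}$ of non-negative numbers with sum $1$, whose support is a connected graph. Loops are allowed. We set $m_i=\sum_jm_{ij}$. Let $Y$ be a Hadamard space (a complete CAT(0) space) with more than one point. The \emph{spectral gap of $G$ with respect to $Y$}, introduced by M.-T. Wang \cite{Wa}, is
$$\lambda(G,Y)=\inf_{y}\frac{\sum_{i<j}m_{ij}\,d(y_i,y_j)^2}{\min_{o\in Y}\sum_im_i\,d(o,y_i)^2},$$
where $y$ runs over non-constant maps $I\to Y$. The number $\lambda(G)=\lambda(G,\RR)\in(0,2]$ is the usual spectral gap of the random walk on $G$. Since $Y$ contains a segment, $\lambda(G,Y)\le\lambda(G)$. We write $\Lambda(G)$ for the infimum of $\lambda(G,Y)$ over all $Y$.

Lower bounds on $\lambda(G,Y)$ give fixed point theorems and obstructions to coarse embeddings, and a basic problem is to obtain them from $\lambda(G)$ (see \cite{Gr2}, \cite{IN}, \cite{KT} and, for general metric targets, \cite[Question 1.2]{Na}). The following theorem solves this problem for bounds that hold in all Hadamard spaces at once.

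\begin{theorem}\label{main}
\begin{enumerate}
\item If $\lambda(G)\ge1$ then $\Lambda(G)=\lambda(G)$.
\item For every $t<1$ the infimum of $\Lambda(G)$ over all $G$ with $\lambda(G)\ge t$ is zero.
\end{enumerate}
\end{theorem}

The second part comes from a construction of M. Gromov and T. Kondo (see \cite{Gr1}, \cite{Ko}), and the new assertion is the first one. H. Izeki and S. Nayatani \cite{IN} proved that $\lambda(G,Y)\ge(1-\delta(Y))\lambda(G)$ for a certain invariant $\delta(Y)\in[0,1]$, but by \cite{Ko} this invariant can be equal to $1$. Equality $\Lambda(G)=\lambda(G)$ was known for special graphs. For example, for cycles it follows from Gromov's Wirtinger inequalities \cite{Gr1}. We refer to \cite{ANN} for other quadratic inequalities in Hadamard spaces.

The condition $\lambda(G)\ge1$ says that $(m_{ij})$ has only one positive eigenvalue, so Theorem \ref{main} is a nonlinear Hodge index theorem. This allows us to use it as the first step of an induction that reaches graphs with small gap.

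A probability measure $\mu$ on the $r$-element subsets of a finite set is called \emph{log-concave} if the polynomial $\sum_S\mu(S)\prod_{i\in S}z_i$ is log-concave on the positive orthant. By \cite{AOV} (see also \cite{BrH}) the uniform measure on the bases of any matroid has this property. A step of the \emph{exchange walk} removes a uniformly chosen element of $S$ and then samples a new set from $\mu$, conditioned to contain the remaining $r-1$ elements.

\begin{theorem}\label{matroid}
Let $\mu$ be a log-concave measure on $r$-element sets, $r\ge1$. Let $S$ have law $\mu$ and let $S'$ be obtained from $S$ by one step of the exchange walk. Then every map $f$ from the support of $\mu$ to a Hadamard space $Y$ satisfies
$$\frac12\,\EE\, d(f(S),f(S'))^2\ge\frac1r\,\min_{o\in Y}\EE\, d(o,f(S))^2.$$
\end{theorem}

For $Y=\RR$ this is the theorem of N. Anari, K. Liu, S. Oveis Gharan and C. Vinzant \cite{ALOV} that proves the Mihail--Vazirani conjecture. The constant is attained for product measures. We also extend to Hadamard targets I. Oppenheim's trickle-down theorem (Theorem \ref{trickle}) and Hilbert's spectral form of Minkowski's quadratic inequality (Theorem \ref{polytope}).

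There is one natural question that we do not settle. If $G$ is the incidence graph of a finite projective plane then $\Lambda(G)\le1/2$, and equality is the estimate needed in the harmonic map approach to superrigidity for buildings of type $\tilde A_2$ (see \cite{IN}, \cite{Pa}). In the appendix we prove only that $\Lambda(G)>0.41$.

The proofs take place in tangent cones, where a spectral gap becomes an inequality for families of vectors with vanishing weighted sum. It suffices to prove this inequality for one system of weights, possibly degenerate. The main new step is Lemma \ref{line}, which treats the kernel $(s-t)^2$ on the real line by integrating along a path of barycentres.

\section{Preliminaries}

We use \cite{BH} for standard facts on CAT(0) and CAT(1) spaces. All random variables take finitely many values.

\subsection{Barycentres}

Let $y$ be a random point of a Hadamard space $Y$. The function $o\mapsto\EE\,d(o,y)^2$ attains its minimum $\Var y$ at a unique point $b$, the \emph{barycentre} of $y$, and
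$$\EE\,d(o,y)^2\ge\Var y+d(o,b)^2$$
for all $o\in Y$ (see \cite[Section 4]{St}). Applying this twice, we see that independent random points $y,y'$ satisfy
\begin{equation}\label{indep}
\EE\,d(y,y')^2\ge\Var y+\Var y'.
\end{equation}

\subsection{Cones}

By a \emph{cone} we mean the Euclidean cone $C$ over a complete CAT(1) space. It is a Hadamard space. Let $|x|$ be the distance from $x$ to the vertex $0$ and set
$$\ip xy=\tfrac12\left(|x|^2+|y|^2-d(x,y)^2\right).$$
This function is positively homogeneous in each variable and $|y|$-Lipschitz in $x$. Let $x\oplus y$ be twice the midpoint of $x$ and $y$. The rays through $x$ and $y$ bound a flat sector or form a line, so $d(x\oplus y,x)=|y|$ and the first of the following relations holds:
\begin{equation}\label{two}
|x\oplus y|^2=|x|^2+2\ip xy+|y|^2,\qquad \ip{x\oplus y}z\ge\ip xz+\ip yz.
\end{equation}
The second follows from the first and the CAT(0) inequality for the midpoint (cf. \cite{IN}).

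For $x_1,\dots,x_k\in C$ consider the function $\Phi(z)=2\sum_i\ip{x_i}z-|z|^2$. Up to an additive constant it equals $-\frac1k\sum_id(z,kx_i)^2$, so it has a unique maximum point $s$. We denote this point by $\bigoplus_ix_i$. Comparing $s$ with $s\oplus ty$ and with $(1\pm t)s$ for small $t>0$, we get
\begin{equation}\label{sum}
\sum_i\ip{x_i}y\le\ip sy\quad\text{for all }y\in C,\text{ with equality for }y=s.
\end{equation}
In particular, $\max\Phi=|s|^2$. Conversely, \eqref{sum} characterizes $s$, because it gives $\Phi(z)\le2\ip sz-|z|^2\le|s|^2=\Phi(s)$. For $k=2$ we recover $x_1\oplus x_2$. Note that the operation $\oplus$ need not be associative.

If $w_i\ge0$ and $W=\sum_i w_i>0$ then the barycentre of the points $x_i$ with weights $w_i$ is $W^{-1}\bigoplus_iw_ix_i$, and
\begin{equation}\label{pyth}
\min_{o\in C}\sum_iw_i\,d(o,x_i)^2=\sum_iw_i|x_i|^2-\frac1W\Big|\bigoplus_iw_ix_i\Big|^2.
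\end{equation}
We say that $(x_i)$ is \emph{$w$-balanced} if $\bigoplus_iw_ix_i=0$. Equivalently, $\sum_iw_i\ip{x_i}y\le0$ for all $y\in C$.

\subsection{Tangent cones}

The completed tangent cone $T_oY$ of a Hadamard space is a cone. The map $\log_o:Y\to T_oY$ is $1$-Lipschitz and $|\log_oy|=d(o,y)$. If $o$ is the barycentre of points $y_i$ with weights $w_i$ then $(\log_oy_i)$ is $w$-balanced by the first variation formula.

Now let $C$ be the cone over $\Sigma$, let $e\in\Sigma$ and let $C'$ be the completed tangent cone of $\Sigma$ at $e$. If $x\in C$ makes angle $\alpha\in[0,\pi]$ with $e$, let $x^\perp\in C'$ be the vector of length $|x|\sin\alpha$ pointing from $e$ towards $x/|x|$. We also set $0^\perp=0$. The comparison form of the spherical law of cosines gives
\begin{equation}\label{split}
\ip xy\le\ip xe\ip ye+\ip{x^\perp}{y^\perp},
\end{equation}
with equality if $x=y$ or if one of $x,y$ is a multiple of $e$. If $e_t$ is a unit speed geodesic in $\Sigma$ leaving $e$ in direction $\xi$, then the first variation formula reads
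\begin{equation}\label{firstvar}
\ip x{e_t}=\ip xe+t\ip{x^\perp}\xi+o(t).
\end{equation}

\section{Nonlinear spectral gaps}

\subsection{Change of polarization}

A real symmetric matrix $Q=(Q_{ij})_{i,j\in I}$ is called \emph{admissible} if $Q_{ij}\ge0$ for $i\ne j$. It is called \emph{hyperbolic} if it has at most one positive eigenvalue, counted with multiplicity. For a family $x=(x_i)_{i\in I}$ in a cone we set
$$Q(x)=\sum_{i,j}Q_{ij}\ip{x_i}{x_j}.$$
A \emph{polarization} is a non-zero vector $w\in\RR_{\ge0}^I$. We say that $Q$ \emph{satisfies the Hodge inequality for $w$} if $Q(x)\le0$ for every $w$-balanced family in every cone.

The next proposition is a counterpart of A. Langer's change of polarization for Bogomolov's inequality \cite[Proposition 3.1]{La}. As there, it is important to allow degenerate polarizations.

\begin{proposition}\label{change}
Let $Q$ be admissible and let $h\in\RR_{>0}^I$ be such that $Qh$ is a polarization. Then the following conditions are equivalent.
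\begin{enumerate}
\item $Q$ satisfies the Hodge inequality for some polarization.
\item For all points $y_i$ of any Hadamard space we have
$$\sum_{i<j}Q_{ij}h_ih_j\,d(y_i,y_j)^2\ge\min_o\sum_ih_i(Qh)_i\,d(o,y_i)^2.$$
\item $Q$ satisfies the Hodge inequality for $Qh$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every family $(z_i)$ in a cone satisfies
\begin{equation}\label{ground}
Q\big((h_iz_i)_i\big)=\sum_ih_i(Qh)_i|z_i|^2-\sum_{i<j}Q_{ij}h_ih_j\,d(z_i,z_j)^2.
\end{equation}
Assume that (1) holds for $w$. Let $o$ be the barycentre of the points $y_i$ with weights $w_ih_i$, and set $z_i=\log_oy_i$. Then $(h_iz_i)$ is $w$-balanced, so \eqref{ground} is non-positive. Since $|z_i|=d(o,y_i)$ and $d(z_i,z_j)\le d(y_i,y_j)$, we get (2).

Assume (2) and let $(x_i)$ be $Qh$-balanced. For the points $z_i=x_i/h_i$ the minimum in (2) is attained at the vertex. So \eqref{ground} gives $Q(x)\le0$, which proves (3). The remaining implication is trivial.
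\end{proof}

For a weighted graph $G$ and $t>0$ let $Q_t$ be the matrix with entries $m_{ij}-(1-t)m_i\delta_{ij}$. Taking $h=(1,\dots,1)$ we obtain the following criterion.

\begin{corollary}\label{criterion}
We have $\Lambda(G)\ge t$ if and only if $Q_t$ satisfies the Hodge inequality for some polarization.
\end{corollary}

\subsection{The Hodge inequality for non-negative matrices}

\begin{lemma}\label{line}
Let $x_1,\dots,x_N$ be points of a cone with $\bigoplus_ix_i=0$. Then for all real numbers $s_1,\dots,s_N$ we have
$$\sum_{i<j}(s_i-s_j)^2\ip{x_i}{x_j}\le0.$$
\end{lemma}

\begin{proof}
We may order the points so that $s_1\le\dots\le s_N$. For $b\in[s_1,s_N]$ set
$$P(b)=\bigoplus_i(b-s_i)_+x_i,\qquad \psi(b)=|P(b)|^2=\max_z\Big(2\sum_i(b-s_i)_+\ip{x_i}z-|z|^2\Big).$$
The maximum can be taken over a bounded set independent of $b$, so $\psi$ is Lipschitz. Let $b\notin\{s_1,\dots,s_N\}$ be a point at which $\psi$ is differentiable. If we fix $z=P(b)$, the expression in parentheses becomes a function that is bounded above by $\psi$ and agrees with it at $b$. Hence
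$$\psi'(b)=2\sum_{s_i<b}\ip{x_i}{P(b)}.$$
Using first \eqref{sum} for $P(b)$ and then the assumption $\bigoplus_ix_i=0$, we get
$$\sum_{s_i<b<s_j}(b-s_i)\ip{x_i}{x_j}\le\sum_{s_j>b}\ip{P(b)}{x_j}\le-\sum_{s_i<b}\ip{P(b)}{x_i}=-\frac12\psi'(b).$$
Now we integrate over $[s_1,s_N]$. Since $\psi(s_1)=0$, this gives
$$\sum_{i<j}(s_j-s_i)^2\ip{x_i}{x_j}\le-\psi(s_N)\le0.\qedhere$$
\end{proof}

\begin{theorem}\label{hodge}
A hyperbolic matrix $Q$ with non-negative entries satisfies the Hodge inequality for some polarization.
\end{theorem}

\begin{proof}
We can assume that $Q\ne0$. By the Perron--Frobenius theorem its largest eigenvalue is positive and has a non-negative eigenvector. The other eigenvalues are non-positive, so
$$Q_{ij}=w_iw_j-v_i\cdot v_j$$
for some polarization $w$ and vectors $v_i$ in a Euclidean space. Since $Q_{ii}\ge0$, we can write $v_i=w_is_i$ with $\|s_i\|\le1$. Then
$$2Q_{ij}=w_iw_j\left(\|s_i-s_j\|^2+(1-\|s_i\|^2)+(1-\|s_j\|^2)\right).$$
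Let $x$ be $w$-balanced and set $z_i=w_ix_i$. We have $\bigoplus_iz_i=0$ and
$$2Q(x)=\sum_{i,j}\|s_i-s_j\|^2\ip{z_i}{z_j}+2\sum_i(1-\|s_i\|^2)\sum_j\ip{z_j}{z_i}.$$
The first term is non-positive by Lemma \ref{line}, applied to each coordinate of the vectors $s_i$. In the second term every inner sum is non-positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Set $t=\lambda(G)$. The second eigenvalue of the random walk on $G$ is $1-t$, so $Q_t$ is hyperbolic. If $t\ge1$ then its entries are non-negative, and (1) follows from Theorem \ref{hodge} and Corollary \ref{criterion}.

For (2) we recall the construction of Gromov and Kondo. Fix a prime $p\equiv1\pmod4$ with $1-2\sqrt p/(p+1)\ge t$. By \cite{LPS} there are connected $(p+1)$-regular graphs $G$ of arbitrarily large girth $g$ with $\lambda(G)\ge1-2\sqrt p/(p+1)$. With edges of length $2\pi/g$ such a graph is CAT(1). Let us map its vertices to the corresponding unit vectors in the cone over it. Adjacent vertices are then at distance at most $2\pi/g$.

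Balls of radius less than $g/2-1$ in $G$ are trees, so a ball of radius $g/4$ contains a fraction $o(1)$ of the vertices as $g\to\infty$. Hence the mean squared distance between two independent vertices in the cone is at least $2-o(1)$. By the triangle inequality the variance is at least $1/2-o(1)$. Thus $\Lambda(G)=O(g^{-2})$.
\end{proof}

Negative diagonal entries can be allowed for paths and cycles.

\begin{corollary}\label{cycle}
Let $Q$ be admissible and hyperbolic, with at most two non-zero off-diagonal entries in each row. Then $Q$ satisfies the Hodge inequality for some polarization. In particular, $\Lambda(G)=\lambda(G)$ for a cycle with arbitrary weights.
\end{corollary}

\begin{proof}
We use induction on $|I|$. If the diagonal is non-negative then we apply Theorem \ref{hodge}. So let $Q_{ii}=-c<0$. The case $|I|=1$ is now trivial. Otherwise set $z=\bigoplus_{j\ne i}Q_{ij}x_j$. The terms of $Q(x)$ involving $x_i$ add up to at most
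$$2\ip z{x_i}-c|x_i|^2\le|z|^2/c.$$
Since $z$ has at most two non-zero summands, \eqref{two} computes $|z|^2$. We get $Q(x)\le Q'((x_j)_{j\ne i})$, where $Q'_{jk}=Q_{jk}+Q_{ij}Q_{ik}/c$. The matrix $Q'$ is a Schur complement of $Q$, so it is hyperbolic. It is admissible and it again has at most two non-zero off-diagonal entries in each row. It remains to take a polarization that works for $Q'$ and extend it by $w_i=0$.
\end{proof}

\subsection{Extremal maps}

Let $a_{ij}=a_{ji}\ge0$, $i\ne j$, be weights whose support is a connected graph on $I$, and let $m_i>0$. Set $a_i=\sum_{j\ne i}a_{ij}$ and
$$\cE(y)=\sum_{i<j}a_{ij}\,d(y_i,y_j)^2,\qquad\cV(y)=\min_o\sum_im_i\,d(o,y_i)^2.$$
Let $\Lambda$ be the infimum of $\cE/\cV$ over all non-constant maps to Hadamard spaces. The following lemma provides a substitute for an eigenfunction.

\begin{lemma}\label{eigen}
We have $\Lambda>0$. Moreover, in some cone $C$ there is a non-zero $m$-balanced family $(x_i)$ such that
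$$\sum_{j\ne i}a_{ij}\ip{x_j}y\le(a_i-\Lambda m_i)\ip{x_i}y$$
for all $i\in I$ and $y\in C$, with equality for $y=x_i$.
\end{lemma}

\begin{proof}
Take a minimizing sequence of maps, rescaled so that $\cV=1$. Their values stay at bounded distance from their barycentres. The ultralimit of the targets, based at these barycentres, is a Hadamard space, and the limit map has $\cV=1$ and $\cE=\Lambda$. Connectedness implies that $\Lambda>0$. Composing with $\log$ at the barycentre preserves $\cV$ and does not increase $\cE$. So the infimum is attained by an $m$-balanced family $x$ in a cone $C$.

Let $x'$ be obtained from $x$ by replacing $x_i$ with a point $z$, and let $s=\bigoplus_jm_jx_j'$. Since $x$ is balanced,
$$|s|^2=\sum_jm_j\ip{x_j'}s\le m_i\big(\ip zs-\ip{x_i}s\big)\le m_i\,d(z,x_i)\,|s|.$$
So \eqref{pyth} gives $\cV(x')=\sum_jm_j|x_j'|^2-O(d(z,x_i)^2)$. The inequality $\cE(x')\ge\Lambda\cV(x')$ now shows that the function
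$$F(z)=2\sum_{j\ne i}a_{ij}\ip{x_j}z-(a_i-\Lambda m_i)|z|^2$$
satisfies $F(z)\le F(x_i)+O(d(z,x_i)^2)$. Taking $z=x_i\oplus ty$, using \eqref{two} and letting $t\to0$, we get the required inequality. Taking $z=(1-t)x_i$ we get the opposite inequality for $y=x_i$.
\end{proof}

Let $G$ be a weighted graph, let $(u,v)$ be a random pair with law $(m_{ij})$, and set $\rho=1-\Lambda(G)<1$. In this case the lemma gives a family with $\EE|x_u|^2=1$ and
\begin{equation}\label{harm}
\EE\big(\ip{x_v}y\,\big|\,u\big)\le\rho\ip{x_u}y\quad\text{for all }y,\text{ with equality for }y=x_u.
\end{equation}
In particular, $\EE\ip{x_u}{x_v}=\rho$. With this at hand, Oppenheim's argument from \cite{Op} works for Hadamard targets.

\begin{theorem}\label{trickle}
Let $(u,v,w)$ be an exchangeable random triple of distinct elements. Assume that the law of $(u,v)$ is a weighted graph $G$ and that each conditional law of $(v,w)$ given $u$ is a weighted graph $G_u$. If $\Lambda(G_u)\ge t>0$ for all $u$ then $\Lambda(G)\ge2-1/t$.
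\end{theorem}

\begin{proof}
Take $x$ as in \eqref{harm} and let $s_u$ be the barycentre of $x_v$ given $u$. By \eqref{sum} and \eqref{harm} we have $|s_u|^2\le\rho\ip{x_u}{s_u}$, so $|s_u|\le|\rho||x_u|$. Averaging the inequalities for the graphs $G_u$ and using \eqref{pyth}, we obtain
$$1-\rho=\tfrac12\EE\,d(x_v,x_w)^2\ge t\,(1-\EE|s_u|^2)\ge t(1-\rho^2).$$
Hence $1+\rho\le1/t$.
\end{proof}

Any pair of random variables $(u,v)$ with connected support defines a bipartite weighted graph $G$ on the disjoint union of their ranges, with $m_{ij}=m_{ji}=\frac12\PP(u=i,v=j)$. We write $\rho(u,v)=1-\Lambda(G)$.

\begin{lemma}\label{bip}
Let $\rho=\rho(u,v)$.
\begin{enumerate}
\item If $\rho\le\sigma$ for some $\sigma\in(0,1)$, then all maps $f,g$ to a Hadamard space satisfy
$$\EE\,d(f(v),g(u))^2\ge(1-\sigma^2)\Var f(v).$$
\item If $\rho>0$ then there is a map $x$ from the vertices of $G$ to a cone such that $\EE|x_u|^2=\EE|x_v|^2=1$, the barycentre of $x_v$ given $u$ is $\rho x_u$, and the barycentre of $x_u$ given $v$ is $\rho x_v$. The families $(x_u)$ and $(x_v)$ are balanced for the laws of $u$ and $v$, respectively.
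\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the matrix $Q=Q_{1-\sigma}$ satisfies the Hodge inequality by Corollary \ref{criterion}. Let $h$ be equal to $1/\sigma$ on the range of $u$ and to $1$ on the range of $v$. Then $Qh$ vanishes on the first range and equals $(1/\sigma-\sigma)m$ on the second one. So the assertion is Proposition \ref{change} (2).

In (2) we take the family from \eqref{harm}. The statement about barycentres follows from \eqref{sum}. Both $\rho\EE|x_u|^2$ and $\rho\EE|x_v|^2$ are equal to $\EE\ip{x_u}{x_v}$, which gives the normalization. Finally, for every $y$ we have
$$\EE\ip{x_v}y\le\rho\,\EE\ip{x_u}y\le\rho^2\,\EE\ip{x_v}y.$$
Since $\rho<1$, this shows that $(x_v)$ is balanced. The argument for $(x_u)$ is symmetric.
\end{proof}

\subsection{Log-concave measures}

Let $\mu$ be a log-concave measure on $r$-element sets and let $g$ be its generating polynomial. We discard elements that occur with probability zero. Two standard properties of $\mu$ will be needed.

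First, the law of $S\setminus\{i\}$ conditioned on $i\in S$ is log-concave, since its generating polynomial is proportional to $\lim_{z_i\to\infty}g/z_i$. Second, the Hessian $Q$ of $g$ at $\mathbf 1=(1,\dots,1)$ is hyperbolic, since log-concavity bounds it above by a matrix of rank one. We have $Q_{ii}=0$, $Q_{ij}=\PP(i,j\in S)$ for $i\ne j$, and $(Q\mathbf 1)_i=(r-1)\PP(i\in S)$.

For a map $f$ to a Hadamard space and $0\le k\le r$ set
$$V_k(f)=\EE\,\Var\big(f(S)\,\big|\,T\big),$$
where $T$ is a uniformly chosen $k$-element subset of $S$.

\begin{theorem}\label{blocks}
We have $V_k(f)\ge(1-k/r)V_0(f)$.
\end{theorem}

\begin{proof}
It is enough to treat $k=1$ for all log-concave measures. Indeed, this case, applied to the conditional laws, gives $V_{k+1}\ge\frac{r-k-1}{r-k}V_k$, and the product of these factors telescopes.

For $k=1$ we use induction on $r$. There is nothing to prove for $r=1$, so let $r\ge2$. Let $(i,j)$ be a uniformly chosen ordered pair of distinct elements of $S$. The support of $(i,S)$ is connected, as otherwise $Q$ would split into two non-zero non-negative blocks and would have two positive eigenvalues. By Lemma \ref{bip} (1), applied to $f$ and its conditional barycentres given $i$, it suffices to show that $\rho=\rho(i,S)\le1/\sqrt r$.

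We can assume that $\rho>0$. Let $x_i$, $x_S$ be as in Lemma \ref{bip} (2). The family $(x_i)$ is $Q\mathbf 1$-balanced, so Theorem \ref{hodge} and Proposition \ref{change} give $\EE\ip{x_i}{x_j}\le0$. By \eqref{two} this means that $\EE|x_i\oplus x_j|^2\le2$. Let $z$ be the barycentre of $x_S$ given $(i,j)$. Then \eqref{sum}, \eqref{two} and the Cauchy--Schwarz inequality give
$$2\rho=\EE\big(\ip{x_S}{x_i}+\ip{x_S}{x_j}\big)\le\EE\big(\ip z{x_i}+\ip z{x_j}\big)\le\EE\ip z{x_i\oplus x_j}\le\sqrt{2\,\EE|z|^2}.$$
So by \eqref{pyth} the map $S\mapsto x_S$ has
$$V_1=1-\rho^2,\qquad V_2=1-\EE|z|^2\le1-2\rho^2.$$
On the other hand, the induction assumption for the conditional laws given $i$ yields $V_2\ge\frac{r-2}{r-1}V_1$. Thus $(r-1)(1-2\rho^2)\ge(r-2)(1-\rho^2)$, i.e., $r\rho^2\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{matroid}]
Given the $r-1$ elements that are kept, the sets $S$ and $S'$ are independent and have the same law. So by \eqref{indep} and Theorem \ref{blocks}
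$$\tfrac12\EE\,d(f(S),f(S'))^2\ge V_{r-1}(f)\ge V_0(f)/r.\qedhere$$
\end{proof}

\subsection{Minkowski's inequality for polytopes}

Let $P\subset\RR^n$, $n\ge2$, be a simple polytope containing the origin in its interior. Let $F_i$ be its facets, with outer unit normals $u_i$ and support numbers $h_i>0$. We write $i\sim j$ if $F_i$ and $F_j$ are adjacent, and we denote by $\theta_{ij}$ the angle between $u_i$ and $u_j$.

We recall some classical facts (see \cite[Chapters 5 and 7]{Sc}). Near $h$ the volume is a homogeneous polynomial $V$ of degree $n$ in the support numbers, and $A_i=\partial_iV$ is the volume of $F_i$. The Hessian $Q$ of $V$ at $h$ has off-diagonal entries
$$Q_{ij}=\frac{\vol_{n-2}(F_i\cap F_j)}{\sin\theta_{ij}}\quad\text{for }i\sim j,$$
and its other off-diagonal entries vanish. It satisfies $Qh=(n-1)A$ and it does not change if we translate $P$. By the Brunn--Minkowski theorem the functions $V^{1/n}$ and $A_i^{1/(n-1)}$ are concave near $h$. In particular, $Q$ is hyperbolic.

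\begin{theorem}\label{polytope}
For all points $y_i$ of any Hadamard space we have
$$\sum_{i<j}Q_{ij}h_ih_j\,d(y_i,y_j)^2\ge(n-1)\min_o\sum_ih_iA_i\,d(o,y_i)^2.$$
\end{theorem}

Equality holds for $y_i=u_i/h_i\in\RR^n$. The induction below follows the Bochner method of Y. Shenfeld and R. van Handel \cite{SH}.

\begin{proof}
For $n=2$ we use Corollary \ref{cycle} and Proposition \ref{change}. Let $n\ge3$ and assume the theorem in dimension $n-1$. Apply Lemma \ref{eigen} with $a_{ij}=Q_{ij}h_ih_j$ and $m_i=h_iA_i$, and set $\tau=n-1-\Lambda<n-1$. We need to show that $\tau\le0$.

Multiplying the $j$-th vector of the extremal family by $h_j$, we get a non-zero family $x$ such that
\begin{equation}\label{polyeigen}
\sum_jQ_{ij}\ip{x_j}y\le\frac{\tau A_i}{h_i}\ip{x_i}y
\end{equation}
for all $i$ and $y$, with equality for $y=x_i$. Hence $Q(x)=\tau M$, where $M=\sum_iA_i|x_i|^2/h_i>0$. Let $T^i$ be the Hessian of $A_i$ at $h$. We claim that
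\begin{equation}\label{local}
T^i(x)\le\frac{n-2}{n-1}\cdot\frac{\tau^2A_i|x_i|^2}{h_i^2}.
\end{equation}

The facet $F_i$ is a simple polytope with support numbers $(h_j-h_i\cos\theta_{ij})/\sin\theta_{ij}$, $j\sim i$. So $T^i$ involves only $i$ and its neighbours, and for $j,k\sim i$ we have
$$T^i_{jk}=\frac{Q^i_{jk}}{\sin\theta_{ij}\sin\theta_{ik}},$$
where $Q^i$ is the Hessian of the volume polynomial of $F_i$. In particular, $T^i_{jk}\ge0$ if $i,j,k$ are distinct. By the induction assumption and Proposition \ref{change}, $Q^i$ satisfies the Hodge inequality for the polarization $(\vol_{n-2}(F_i\cap F_j))_{j\sim i}$. Therefore
\begin{equation}\label{facet}
T^i(z)\le0\quad\text{whenever }z_i=0\text{ and }\bigoplus_{j\ne i}Q_{ij}z_j=0.
\end{equation}

If $x_i=0$ then \eqref{polyeigen} shows that \eqref{facet} applies to $x$, which proves the claim. Otherwise set $e=x_i/|x_i|$ and $s_j=\ip{x_j}e$. By \eqref{split}, including its equality cases,
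$$T^i(x)\le T^i(s)+T^i(x^\perp).$$
Put $y=e_t$ in \eqref{polyeigen}. We have equality at $t=0$ and $x_i^\perp=0$, so \eqref{firstvar} gives $\sum_{j\ne i}Q_{ij}\ip{x_j^\perp}\xi\le0$ for all directions $\xi$. Thus $T^i(x^\perp)\le0$ by \eqref{facet}. Concavity of $A_i^{1/(n-1)}$ gives
$$T^i(s)\le\frac{n-2}{n-1}\cdot\frac{\big(\sum_jQ_{ij}s_j\big)^2}{A_i},$$
and $\sum_jQ_{ij}s_j=\tau A_i|x_i|/h_i$ by the equality case of \eqref{polyeigen}. This proves \eqref{local}.

By Euler's identity $\sum_ih_iT^i=(n-2)Q$. So summing \eqref{local} with weights $h_i$ we get $\tau M\le\tau^2M/(n-1)$. Since $\tau<n-1$, this forces $\tau\le0$.
\end{proof}

\section{Appendix: projective planes}

Let $G$ be the incidence graph of a projective plane of order $q\ge2$, with equal weights on the edges. With edges of length $\pi/3$ it is CAT(1), and its inclusion into the cone over it shows that $\Lambda(G)\le1/2$. Averaging Gromov's Wirtinger inequalities over the hexagons of $G$, as in \cite{Pa}, gives
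$$\Lambda(G)\ge\frac{2(q^2+q+1)}{7q^2+4q+1}.$$
This bound decreases from $14/37$ to $2/7$. The following proposition improves it for every $q$, but it does not reach $1/2$.

\begin{proposition}
The number $\rho=1-\Lambda(G)$ satisfies $2\rho^3+\rho\le1$. In particular, $\Lambda(G)>0.41$.
\end{proposition}

\begin{proof}
We can assume that $\rho>0$. Let $x_p$, $x_l$ be the vectors attached to points and lines by Lemma \ref{bip} (2). Let $a$, $a'$ and $b$ be the mean inner products over pairs of distinct points, pairs of distinct lines and non-incident point--line pairs, respectively. Both families are balanced, so $a,a'\le0$. If $p\notin l$ then by \eqref{sum} the mean of $\ip{x_{p'}}{x_p}$ over $p'\in l$ is at most $\rho\ip{x_l}{x_p}$. Averaging, we get $a\le\rho b$, and dually $a'\le\rho b$.

Let $p,l,p',l'$ be a non-backtracking path and let $0<t<1$. Apply \eqref{indep} to a random point equal to $x_{p'}$ or $x_p$ and a random point equal to $x_l$ or $x_{l'}$, in both cases with probabilities $t$ and $1-t$. After averaging over all such paths we obtain
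$$t(1-t)(2\rho-a-a')\le t^2(1-\rho)+(1-t)^2(1-b).$$
The left hand side is at least $2t(1-t)\rho(1-b)$. Optimizing in $t$ gives
\begin{equation}\label{path}
\rho^2(1-b)\le1-\rho.
\end{equation}

Now let $p_1,p_2,p_3$ be a random non-collinear triple, let $l_i$ be the side opposite to $p_i$, and set
$$Z=(x_{p_1}\oplus x_{p_2})\oplus x_{p_3},\qquad Z'=(x_{l_1}\oplus x_{l_2})\oplus x_{l_3}.$$
By \eqref{two} we have $\EE\ip Z{Z'}\ge6\rho+3b$ and $\EE|Z|^2=3+2a+2c$, where $c=\EE\ip{x_{p_1}\oplus x_{p_2}}{x_{p_3}}$. Given $p_1$ and $p_2$, the point $p_3$ is uniform among the $q^2$ points outside $l_3$. Since $(x_p)$ is balanced,
$$q^2c\le-\EE\sum_{p\in l_3}\ip{x_{p_1}\oplus x_{p_2}}{x_p}\le-2(1+qa).$$
Therefore $\EE|Z|^2\le3+2a(1-2/q)\le3$, and dually $\EE|Z'|^2\le3$. The Cauchy--Schwarz inequality now gives $6\rho+3b\le3$, i.e., $1-b\ge2\rho$. Together with \eqref{path} this proves the proposition.
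\end{proof}

\end{document}
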